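\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Strong spatial mixing for list colorings of triangle-free graphs with $6/5$ colors per neighbor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gamarnik, Katz and Misra proved strong spatial mixing for list colorings of triangle-free graphs when each vertex $v$ has at least $\alpha\Delta(v)+\beta$ colors, where $\Delta(v)$ is its degree, $\alpha>1.763\ldots$ and $\beta=\beta(\alpha)$. They asked for a smaller $\alpha$, the conjectured value being $1$. We prove strong spatial mixing on every triangle-free graph of bounded degree with $\alpha=6/5$. The additive constant and the rate of decay are absolute, and nothing is assumed about four-cycles or the growth of the graph. Uniqueness of the Gibbs measure and coupling independence follow in the same range. In place of a recursion for marginals, we prove a maximum principle for the local $L^2$ gradients of solutions to the Poisson equation of the Glauber dynamics.
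\end{abstract}

\section{Introduction}

Color a finite region of a graph uniformly at random from given lists, so that adjacent vertices get different colors. Strong spatial mixing says that changing the colors on part of the boundary has an effect that is exponentially small in the distance to that part. The changed part may be arbitrarily large, and the rest of the boundary may be arbitrarily close. We ask how long the lists must be for this to hold on all triangle-free graphs.

For $q$-colorings of trees of maximum degree $\Delta$ the answer is nearly known. Jonasson \cite{Jon} proved uniqueness of the Gibbs measure for $q\ge\Delta+1$. Strong spatial mixing was proved with about $1.763\Delta$ colors by Ge and \v{S}tefankovi\v{c} \cite{GS}, with about $1.59\Delta$ colors by Efthymiou et al.\ \cite{EGHSV}, and with $\Delta+3$ colors by Chen, Liu, Mani and Moitra \cite{CLMM}, who also treat graphs whose girth is large in terms of $\Delta$. For triangle-free graphs, Goldberg, Martin and Paterson \cite{GMP} reached the ratio $\alpha^*=1.763\ldots$, the root of $\alpha e^{-1/\alpha}=1$, under an amenability assumption. Gamarnik, Katz and Misra \cite{GKM} removed that assumption for lists of size $\alpha\Delta(v)+\beta(\alpha)$ with $\alpha>\alpha^*$. They asked for a smaller ratio and recorded the conjecture that $\Delta(v)+2$ colors suffice. We know of no published improvement for the whole class. Here we obtain the ratio $6/5$, which closes almost three quarters of the gap. We do not prove the conjecture itself.

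Spatial mixing implies uniqueness of the Gibbs measure, and the estimates behind it underlie deterministic counting algorithms. Such algorithms are known above the ratio $\alpha^*$ on triangle-free graphs \cite{LSS}, and from the ratio $1.809$ on general graphs of large degree \cite{CV,CFGZZ}. Randomized sampling has recently gone much further. Mizgerd \cite{Miz} proved that the Glauber dynamics mixes rapidly on all graphs for $q\ge\Delta+2$, and reports an independent proof by Shao and Shi. Boban et al.\ \cite{Bob} proved optimal mixing for $q\ge(1+\delta)\Delta$ and large $\Delta$. These theorems do not settle the present question. A spectral gap bounds the effect of one distant vertex, but the boundary at distance $\ell$ may have about $\Delta^\ell$ vertices. For example, the Ising model on a tree keeps a uniform spectral gap beyond its uniqueness threshold \cite{BKMP}.

Our approach follows Helffer and Sj\"ostrand \cite{HS} and Menz \cite{Menz}, who bound covariances of continuous spins by differentiating the Poisson equation one coordinate at a time. Summed over all coordinates, this is the Bochner method for spectral gaps \cite{BCDP}. That method was applied to colorings by Li and Oveis Gharan \cite{LO} and by Chen and Liu \cite{CL}, whose reduction to stars in graphs of girth at least five is the closest precedent for our argument. We need an inequality at each vertex separately, and it must survive arbitrarily many four-cycles. The main new step is to test the equation at a neighbor $u$ of $v$ against a weight that depends on how many other neighbors of $v$ share the color of $u$. This weight commutes with every update outside the neighborhood of $v$, so four-cycles never have to be examined. Our bound on the mean number of available colors is the convexity argument of \cite{GMP,GKM}.

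Section~\ref{sec:def} states the main theorem. Section~\ref{sec:prelim} derives it, and two corollaries, from a covariance inequality. Section~\ref{sec:proof} proves that inequality, and Section~\ref{sec:conc} discusses what remains open.

\section{Definitions and Main Result}\label{sec:def}

Let $G$ be a finite or countable simple graph with vertex set $V$ and maximum degree $\Delta<\infty$. We write $N(v)$ for the set of neighbors of $v$, $N[v]=N(v)\cup\{v\}$, $\Delta(v)=|N(v)|$, and $d(\cdot,\cdot)$ for the distance between vertices or sets. Each vertex has a list $L(v)\subseteq\{1,\dots,q\}$. A \emph{coloring} $\sigma$ chooses $\sigma_v\in L(v)$ for each $v$ so that adjacent vertices get different colors.

For a finite set $\Psi\subseteq V$, let $\partial\Psi$ consist of the vertices outside $\Psi$ with a neighbor in $\Psi$. A \emph{boundary condition} $C$ assigns colors to some or all vertices of $\partial\Psi$. Let $\mu^C_\Psi$ be the uniform measure on the colorings of $G[\Psi]$ in which no vertex receives a color that $C$ assigns to one of its neighbors. A \emph{Gibbs measure} is a probability measure on colorings of $G$ whose conditional law on each finite $\Psi$, given the colors $C$ elsewhere, is $\mu_\Psi^C$. We write $\|\mu-\mu'\|_\Lambda$ for the total variation distance on $\Lambda$, that is, the largest difference between the probabilities of an event determined by the colors in $\Lambda$.

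\begin{defin}
The pair $(G,L)$ has \emph{strong spatial mixing} if there are $A,\theta>0$ such that
\[
\|\mu_\Psi^{C_1}-\mu_\Psi^{C_2}\|_\Lambda\le A|\Lambda|e^{-\theta d(\Lambda,W)}
\]
for all finite sets $\Lambda\subseteq\Psi\subseteq V$, all $W\subseteq\partial\Psi$, and all boundary conditions $C_1,C_2$ that agree outside $W$.
\end{defin}

This is the notion used in \cite{GKM}. Throughout the paper $\rho=0.9995$, and $\beta\ge10$ is a sufficiently large absolute constant, which is fixed in the proof of Lemma~\ref{lem:contract}.

\begin{assumption}\label{ass}
The graph $G$ is triangle-free, and every vertex $v$ satisfies
\[
|L(v)|\ge\tfrac65\Delta(v)+\beta .
\]
\end{assumption}

\begin{thm}\label{thm:main}
Under Assumption~\ref{ass}, the pair $(G,L)$ has strong spatial mixing. More precisely, in the notation of the definition,
\begin{equation}\label{eq:main}
\|\mu_\Psi^{C_1}-\mu_\Psi^{C_2}\|_\Lambda\le\frac{\Delta^2}{1-\rho}\,\min\{|\Lambda|,|W|\}\,\rho^{\,d(\Lambda,W)-2}.
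\end{equation}
\end{thm}

In particular the theorem covers $q$-colorings of triangle-free graphs with $q\ge1.2\Delta+\beta$.

\section{Preliminary technical results}\label{sec:prelim}

When $G$ is finite, $\E$, $\Cov$, $\ip\cdot\cdot$ and $\|\cdot\|$ denote expectation, covariance, inner product and $L^2$ norm under the uniform measure on its colorings. Let $P_v$ be conditional expectation given the colors of all vertices other than $v$, and let $D_v=I-P_v$. Both are orthogonal projections.

\begin{thm}\label{thm:cov}
Let $G$ be finite and let $(G,L)$ satisfy Assumption~\ref{ass}. Let $\psi$ and $f$ be functions of the coloring, where $f$ depends only on the colors in $U\subseteq V$. Then
\[
|\Cov(\psi,f)|\le\frac1{1-\rho}\,\max_{x\in V}\|D_xf\|\,\sum_{v\in V}\rho^{\,d(v,U)}\|D_v\psi\| .
\]
\end{thm}

The function $f$ enters only through a maximum over vertices. This is what allows the boundary to be exponentially large.

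\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\Lambda$ and $W$ are nonempty and that $\ell=d(\Lambda,W)\ge2$, since otherwise \eqref{eq:main} is trivial. Let $F$ be the set of edges between $\Psi$ and $W$. For $\xi\in\{1,2\}^F$ we define lists on $G[\Psi]$ as follows. For each edge $e=uw$ with $u\in\Psi$ and $w\in\partial\Psi$, delete from $L(u)$ the color $C_{\xi_e}(w)$ if $e\in F$, and the color $C_1(w)$ otherwise. Nothing is deleted if that color is unassigned. A vertex loses at most one color for each edge that it loses, so Assumption~\ref{ass} still holds. Let $\mu^\xi$ be the uniform measure for these lists.

Let $\psi$ be the indicator of an event determined by the colors in $\Lambda$, and let $\Phi(\xi)$ be its mean under $\mu^\xi$. We must bound $|\Phi(2,\dots,2)-\Phi(1,\dots,1)|$.

Fix $\xi$ and $e=uw\in F$, and let $\xi^e$ be $\xi$ with coordinate $e$ changed. The two list assignments differ only at $u$, and $u\notin\Lambda$. If a coloring of $\Psi\setminus\{u\}$ has $a$ extensions to $u$ under $\xi$ and $a'$ under $\xi^e$, then $a,a'\ge\beta$ and $|a-a'|\le1$. Working under $\mu^\xi$, put $f_e=(a'/a)/\E[a'/a]$. Then
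\[
\Phi(\xi^e)-\Phi(\xi)=\Cov(\psi,f_e).
\]
We have $|f_e-1|\le1$, so $\|D_xf_e\|\le1$ for all $x$. Also $f_e$ depends only on the colors in $N(u)\cap\Psi$, and this set is at distance at least $\ell-2$ from $\Lambda$.

At most $\Delta^2$ of the functions $f_e$ depend on any one vertex. Apply Theorem~\ref{thm:cov} to $f=\sum_e\pm f_e$, with signs that make each covariance nonnegative. This gives
\[
\sum_{e\in F}|\Phi(\xi^e)-\Phi(\xi)|\le\frac{\Delta^2}{1-\rho}|\Lambda|\rho^{\ell-2}.
\]
Applying the theorem to each $f_e$, with the roles of the two functions exchanged, gives $|\Cov(f_e,\psi)|\le\Delta\rho^{\ell-2}/(1-\rho)$. Since $|F|\le\Delta|W|$, the displayed bound also holds with $|W|$ in place of $|\Lambda|$.

Finally, let the coordinates of $\xi$ be independent, each equal to $2$ with probability $t$. By the Margulis--Russo formula, the derivative in $t$ of the mean of $\Phi(\xi)$ is at most $\max_\xi\sum_e|\Phi(\xi^e)-\Phi(\xi)|$ in absolute value. Integrating over $t\in[0,1]$ proves \eqref{eq:main}.
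\end{proof}

\begin{cor}
Under Assumption~\ref{ass}, the pair $(G,L)$ has exactly one Gibbs measure.
\end{cor}

\begin{proof}
Existence follows from compactness. For finite $\Lambda$, let $\Psi$ be the set of vertices within distance $\ell$ of $\Lambda$. On $\Psi$, every Gibbs measure is a mixture of the measures $\mu_\Psi^C$. Apply \eqref{eq:main} with $W=\partial\Psi$ and let $\ell\to\infty$.
\end{proof}

A spin system has \emph{$C$-coupling independence} if, for any two assignments to a set of vertices that differ at a single vertex, the resulting measures on the other vertices can be coupled with expected Hamming distance at most $C$. Chen, Feng, Guo, Zhang and Zou \cite{CFGZZ} proved that, for fixed $\Delta$, $C$ and $q\ge\Delta+1$, this property gives a deterministic fully polynomial time approximation scheme (FPTAS) for counting $q$-colorings.

\begin{cor}
Fix $\Delta$ and $q\ge\frac65\Delta+\beta$. The $q$-colorings of finite triangle-free graphs of maximum degree at most $\Delta$ have $C$-coupling independence with $C=C(q,\Delta)$. Hence their number admits an FPTAS.
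\end{cor}

\begin{proof}
Suppose that the two assignments give $v$ the colors $a$ and $b$. Delete the other assigned vertices, remove their colors from the lists of their unassigned neighbors, and give $v$ the full list. Assumption~\ref{ass} holds. Given the colors outside $N[v]$, each neighbor of $v$ has at least two options, and coloring $v$ removes at most one of them. So each color $c$ has probability $p_c\ge2^{-\Delta}/q$ at $v$.

Put $\psi=\one[\sigma_v=a]/p_a-\one[\sigma_v=b]/p_b$. If $f$ is $1$-Lipschitz for the Hamming distance, then $\|D_xf\|\le1$ for all $x$, and Theorem~\ref{thm:cov} gives
\[
\bigl|\E[f\mid\sigma_v=a]-\E[f\mid\sigma_v=b]\bigr|=|\Cov(\psi,f)|\le\frac{\|\psi\|}{1-\rho}\le\frac{(2^{\Delta+1}q)^{1/2}}{1-\rho}.
\]
Kantorovich duality provides the coupling.
\end{proof}

\section{Proof of Theorem~\ref{thm:cov}}\label{sec:proof}

In this section $G$ is finite and Assumption~\ref{ass} holds. The constants in $O(\cdot)$ are absolute; in particular they do not depend on $\beta$. Put
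\[
s_v=|L(v)|-\Delta(v)\ge\Delta(v)/5+\beta .
\]
For $B\subseteq V$, write
\[
D_B=\sum_{x\in B}D_x,\qquad \En_B(h)=\ip h{D_Bh}=\sum_{x\in B}\|D_xh\|^2 .
\]
Thus $-D_V$ generates the Glauber dynamics. The projections at two nonadjacent vertices commute. We begin by computing what happens at adjacent ones.

Let $uv$ be an edge. A \emph{fiber} of $uv$ is the set of colorings with given colors outside $\{u,v\}$. On a fiber, let $S$ be the set of colors of $L(v)$ absent from $N(v)\setminus\{u\}$, and let $T$ be the set of colors of $L(u)$ absent from $N(u)\setminus\{v\}$. Then $|S|\ge s_v+1$ and $|T|\ge s_u+1$. The fiber consists of the pairs $(\sigma_v,\sigma_u)=(c,b)\in S\times T$ with $c\ne b$.

A function $h$ with $P_vh=h$ restricts on the fiber to a function $h(b)$ of $b\in T$. For such $h$ define, fiber by fiber,
\[
\bar h^u=\frac1{|T|}\sum_{b\in T}h(b),\qquad (J_uh)(c,b)=\frac{\one[c\in T]}{|T|-1}\,h(c).
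\]

\begin{lem}\label{lem:edge}
If $uv$ is an edge and $P_vh=h$, then
\begin{gather}
D_vD_uh=-D_vP_uh=D_vJ_u(h-\bar h^u),\label{eq:e1}\\
\|h-\bar h^u\|^2\le2\|D_uh\|^2,\qquad \|D_vP_uh\|^2\le\frac2{s_us_v}\|D_uh\|^2.\label{eq:e2}
\end{gather}
Moreover, every function $g$ satisfies
\begin{equation}\label{eq:e3}
\|D_vD_uP_vg-D_vJ_uP_vD_ug\|\le\frac{3\|D_ug\|+2\|D_vg\|}{s_us_v}.
\end{equation}
\end{lem}

\begin{proof}
Averaging $h$ over $T\setminus\{c\}$ gives $P_uh=\bar h^u-J_u(h-\bar h^u)$. Since $D_vh=D_v\bar h^u=0$, this proves \eqref{eq:e1}.

Write $\sum'$ for the sum over one fiber, and put $\Sigma=\sum_{b\in T}(h(b)-\bar h^u)^2$. Then
\[
\sum\nolimits'(D_uh)^2=\sum_{c\in S}\Bigl(\Sigma-\frac{|T|\,\one[c\in T]}{|T|-1}\,(h(c)-\bar h^u)^2\Bigr)\ge(|S|-2)\Sigma\ge\frac{|S|\,\Sigma}2 .
\]
Also $\sum'(h-\bar h^u)^2\le|S|\Sigma$ and $\sum'(J_u(h-\bar h^u))^2\le\Sigma/(|T|-1)$. Summing over fibers and using \eqref{eq:e1} proves \eqref{eq:e2}.

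For \eqref{eq:e3}, split $g=P_ug+D_ug$. For the first part, use the second inequality of \eqref{eq:e2} twice, the second time with $u$ and $v$ exchanged:
\[
\|D_vD_uP_vP_ug\|=\|D_vP_uP_vP_ug\|\le\frac2{s_us_v}\|D_vP_ug\|\le\frac{2(\|D_vg\|+\|D_ug\|)}{s_us_v}.
\]
For the second part, let $h=P_vD_ug$, so that $\|h\|\le\|D_ug\|$. By \eqref{eq:e1} it suffices to show that $\|J_u\bar h^u\|\le\|h\|/(s_us_v)$. The function $h$ sums to zero on each fiber, which means that $|S||T|\,\bar h^u=\sum_{b\in S\cap T}h(b)$. By Cauchy--Schwarz and $|S\cap T|^2\le|S||T|$,
\[
\sum\nolimits'(J_u\bar h^u)^2=\frac{|S\cap T|\,(\bar h^u)^2}{|T|-1}\le\frac{\sum_{b\in T}h(b)^2}{|S||T|(|T|-1)}\le\frac{\sum'h^2}{s_u^2s_v^2}.
\]
The last step uses that each $b\in T$ occurs at least $|S|-1$ times in the fiber.
\end{proof}

Next we sum over the edges at $v$. For $x\in N(v)$, let $T_x$ be the set of colors of $L(x)$ absent from $N(x)\setminus\{v\}$. As $G$ is triangle-free, these sets depend only on the colors outside $N[v]$. Define
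\[
Y_v(c)=\sum_{x\in N(v)}\frac{\one[c\in T_x]}{|T_x|-1}.
\]
Let $A_v$ be the number of colors of $L(v)$ absent from $N(v)$. For $u\in N(v)$, put
\[
K_{uv}=\bigl|\{x\in N(v)\setminus\{u\}:\sigma_x=\sigma_u\}\bigr|,\qquad Q_{uv}=\one[K_{uv}=0]\,Y_v(\sigma_u).
\]
None of these functions depends on $\sigma_v$. Since $Y_v\le\Delta(v)/\beta$ and $A_v\ge s_v\ge\Delta(v)/5$, we have
\begin{equation}\label{eq:crude}
Q_{uv}/A_v\le5/\beta .
\end{equation}

\begin{lem}\label{lem:star}
If $P_vh=h$, then
\begin{equation}\label{eq:s1}
\|D_vD_{N(v)}h\|^2\le\frac{10}\beta\,\En_{N(v)}(h).
\end{equation}
Every function $g$ satisfies
\begin{equation}\label{eq:s2}
\|D_vD_{N(v)}P_vg\|\le\Bigl(\sum_{u\in N(v)}\E\Bigl[\frac{Q_{uv}}{A_v}(D_ug)^2\Bigr]\Bigr)^{1/2}+\frac{25}\beta\max_{u\in N[v]}\|D_ug\|.
\end{equation}
\end{lem}

\begin{proof}
Let $h_u$, $u\in N(v)$, be functions with $P_vh_u=h_u$. At a coloring with $\sigma_v=c$, Cauchy--Schwarz gives
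\[
\Bigl(\sum_uJ_uh_u\Bigr)^2\le\sum_uY_v(c)\,\frac{\one[c\in T_u]}{|T_u|-1}\,h_u(c)^2,
\]
where $h_u(c)$ is evaluated in the fiber of $uv$ containing that coloring. The sum of the $u$th term over such a fiber is $\sum_{c\in S\cap T}Y_v(c)h_u(c)^2$. For each $c\in S\cap T$, the same fiber contains $|S|-1$ colorings with $\sigma_u=c$, and on these $K_{uv}=0$ and $A_v=|S|-1$. Therefore
\begin{equation}\label{eq:s3}
\Bigl\|\sum_uJ_uh_u\Bigr\|^2\le\sum_u\E\Bigl[\frac{Q_{uv}}{A_v}h_u^2\Bigr].
\end{equation}

Taking $h_u=h-\bar h^u$ and using \eqref{eq:e1}, \eqref{eq:e2} and \eqref{eq:crude} proves \eqref{eq:s1}. For \eqref{eq:s2}, take $h_u=P_vD_ug$. Since $Q_{uv}/A_v$ does not depend on $\sigma_v$, Jensen's inequality lets us replace $h_u^2$ by $(D_ug)^2$ on the right of \eqref{eq:s3}. It remains to add the errors from \eqref{eq:e3}, using $\sum_{u\in N(v)}1/(s_us_v)\le5/\beta$.
\end{proof}

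The next three lemmas bound one term of the sum in \eqref{eq:s2}. Fix an edge $uv$, and abbreviate
\[
B=N(v)\setminus\{u\},\qquad K=K_{uv},\qquad Q=Q_{uv}.
\]
The set $B$ is independent. So, given the colors outside $B$, the colors in $B$ are independent, and each is uniform on a set of size at least $\beta$. If a prime denotes evaluation after resampling the color of $x\in B$, then
\begin{equation}\label{eq:resample}
2\ip\phi{D_x\chi}=\E[(\phi-\phi')(\chi-\chi')].
\end{equation}
We first show that $A_v$ may be replaced by a lower bound for its typical value.

\begin{lem}\label{lem:avail}
For sufficiently large $\beta$, every function $\chi$ satisfies
\[
\Delta(v)\,\E\Bigl[\frac Q{A_v}\chi^2\Bigr]\le1.921\,\E[Q\chi^2]+O(1/\beta)\bigl(\|\chi\|^2+\En_B(\chi)\bigr).
\]
\end{lem}

\begin{proof}
It suffices to prove this conditionally on the colors outside $B$, so we work in that product space. Put $n=|L(v)|$, and let $t_{xc}\le1/\beta$ be the probability that $\sigma_x=c$. We have $\sum_{x\in B}\sum_ct_{xc}\le\Delta(v)\le5n/6$. The inequality $1-t\ge e^{-t/(1-t)}$ and convexity give
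\[
\E A_v\ge\sum_{c\in L(v)}\prod_{x\in B}(1-t_{xc})-1\ge n\exp\Bigl(-\frac{5\beta}{6(\beta-1)}\Bigr)-1\ge0.4345\,n.
\]
The last step holds for large $\beta$, because $n\ge\beta$ and $e^{-5/6}=0.43459\ldots$

We use a standard transport--information estimate (compare \cite{GLWY}): for every $\phi$,
\begin{equation}\label{eq:ti}
|\Cov(A_v,\phi^2)|\le\sqrt{2n\,\En_B(\phi)}\;\|\phi\|.
\end{equation}
To prove it, order $B$, and let $F_x$ be the conditional expectation of $A_v$ given the coordinates up to and including $x$. Then $A_v-\E A_v=\sum_xD_xF_x$. Changing one coordinate changes $A_v$, and hence $F_x$, by at most one. By \eqref{eq:resample},
\[
|\ip{\phi^2}{D_xF_x}|\le\tfrac12\E|\phi^2-\phi'^2|\le\sqrt2\,\|D_x\phi\|\,\|\phi\|.
\]
Summing over $x$ proves \eqref{eq:ti}.

Let $\zeta$ equal $1$ when $A_v\le0.434\,n$, equal $0$ when $A_v\ge0.4342\,n$, and be linear in $A_v$ in between. Put $\phi=\zeta\chi$. Then $|\Cov(A_v,\phi^2)|\ge0.0003\,n\|\phi\|^2$, so \eqref{eq:ti} gives $\|\phi\|^2\le O(1/n)\,\En_B(\phi)$. Changing one coordinate changes $\zeta$ by $O(1/n)$, so \eqref{eq:resample} gives $\En_B(\phi)\le2\En_B(\chi)+O(1/n)\|\chi\|^2$. Hence
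\[
\E\bigl[\one[A_v\le0.434\,n]\,\chi^2\bigr]\le O(1/n)\bigl(\|\chi\|^2+\En_B(\chi)\bigr).
\]
On the event $A_v\le0.434\,n$, we bound $\Delta(v)Q/A_v$ by $5n/\beta$, using \eqref{eq:crude}. Off this event, $\Delta(v)/A_v\le1/(1.2\cdot0.434)<1.921$.
\end{proof}

We now introduce the weight. Let
\[
w_0=1.5,\qquad w_1=0.85,\qquad w_2=0.65,\qquad w_3=0.55,\qquad w_k=0.5\quad(k\ge4).
\]
Put $\omega=w_K$, which is a function of the colors in $N(v)$, and define
\[
H(\chi)=\E[(2\omega-\omega^2)\chi^2]+2\ip{\omega\chi}{D_B\chi}.
\]
The next lemma is a Hardy-type inequality for the birth and death process followed by $K$.

\begin{lem}\label{lem:hardy}
Every function $\chi$ satisfies
\[
1.924\,\E[Q\chi^2]\le(1+1/\beta)H(\chi)+O(1/\beta)\|\chi\|^2.
\]
\end{lem}

\begin{proof}
Again we condition on the colors outside $B$. Let $t_x\le1/\beta$ be the probability that $x\in B$ has the color $\sigma_u$, and put $y=\sum_{x\in B}t_x$. If $\sigma_u\in T_x$, then $t_x\ge1/|T_x|$. Hence $Y_v(\sigma_u)\le(1+1/\beta)y+1/\beta$, and it suffices to prove
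\begin{equation}\label{eq:h1}
H(\chi)\ge1.924\,y\,\E\bigl[\one[K=0]\chi^2\bigr]-\frac9\beta\|\chi\|^2 .
\end{equation}

Define
\[
m_1=2.44+0.712\,y,\quad m_2=1.695+0.18\,y,\quad m_3=1.365+0.055\,y,\quad m_4=1.18,
\]
and
\[
\gamma_k=2w_k-\frac{(w_k+w_{k+1})^2}{m_{k+1}}\quad(0\le k\le3),\qquad \delta_k=m_k-2w_k\quad(1\le k\le4).
\]
Let all other $\gamma_k$ and $\delta_k$ be zero. Note that $\gamma_k\le3$ and $\delta_k\ge0$. For all $k\ge0$ and all real $z,z'$,
\begin{equation}\label{eq:h2}
2(w_kz-w_{k+1}z')(z-z')\ge\gamma_kz^2-\delta_{k+1}z'^2 .
\end{equation}
For $k\le3$ this is the inequality of arithmetic and geometric means. For $k\ge4$ the left side is $(z-z')^2$ and the right side is zero.

Expand $2\ip{\omega\chi}{D_B\chi}$ by \eqref{eq:resample}. Resamplings that preserve $K$ contribute nonnegative terms. By symmetry, those that decrease $K$ contribute the same amount as those that increase it, and to the latter we apply \eqref{eq:h2}. At a coloring with $K=k$, the probabilities of increasing $K$, summed over $x\in B$, total between $y-k/\beta$ and $y$. The probabilities of decreasing $K$ total at most $k$. Since $k\gamma_k\le9$, we obtain
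\[
2\ip{\omega\chi}{D_B\chi}\ge\E\bigl[(y\gamma_K-K\delta_K)\chi^2\bigr]-\frac9\beta\|\chi\|^2 .
\]
Thus \eqref{eq:h1} follows if, for all $k\ge0$ and $y\ge0$,
\begin{equation}\label{eq:h3}
2w_k-w_k^2+y\gamma_k-k\delta_k-1.924\,y\,\one[k=0]\ge0 .
\end{equation}

The left side of \eqref{eq:h3} equals $0.75$ for $k\ge5$ and $0.03$ for $k=4$. For $k\le3$ it has the form
\[
a+by-\frac{(w_k+w_{k+1})^2\,y}{p+ry},\qquad\text{where }p+ry=m_{k+1}.
\]
By Cauchy--Schwarz, $(a+by)(p+ry)\ge(\sqrt{ar}+\sqrt{bp})^2\,y$. So it is enough that $\sqrt{ar}+\sqrt{bp}\ge w_k+w_{k+1}$. The following table verifies this. Its entries are exact, except that the square roots are rounded down.
\[
\begin{array}{c|cccc|cc|c}
k&a&b&p&r&\sqrt{ar}&\sqrt{bp}&w_k+w_{k+1}\\\hline
0&0.75&1.076&2.44&0.712&0.730&1.620&2.35\\
1&0.2375&0.988&1.695&0.18&0.206&1.294&1.50\\
2&0.0875&0.94&1.365&0.055&0.069&1.132&1.20\\
3&0.0025&0.935&1.18&0&0&1.050&1.05
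\end{array}
\]
This proves \eqref{eq:h3} and the lemma.
\end{proof}

We measure the dependence of a function $g$ on a vertex $u$ by
\[
X_u(g)=\|D_uD_VD_ug\| .
\]
This quantity controls both $H$ and all the error terms above.

\begin{lem}\label{lem:norm}
Let $\chi=D_ug$ and $X=X_u(g)$. Then
\begin{gather}
\|\chi\|^2+\En_{V\setminus\{u\}}(\chi)\le X^2,\label{eq:n1}\\
H(\chi)\le\bigl(1+6\sqrt{10/\beta}\,\bigr)X^2.\label{eq:n2}
\end{gather}
Inequality \eqref{eq:n1} also holds when $u$ is an isolated vertex.
\end{lem}

\begin{proof}
Since $D_u\chi=\chi$, the left side of \eqref{eq:n1} equals $\ip\chi{D_uD_V\chi}$, which is at most $\|\chi\|X$. This gives first $\|\chi\|\le X$ and then \eqref{eq:n1}.

Write $N=N(u)$ and $\epsilon=\sqrt{10/\beta}\le1$. Expanding $\|D_uD_V\chi-\omega\chi\|^2\ge0$ gives
\[
X^2\ge2\ip{\omega\chi}{D_uD_V\chi}-\|\omega\chi\|^2 .
\]
The projection $D_u$ commutes with $D_x$ for $x\notin N$, so
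\[
D_uD_V\chi=\chi+D_B\chi+\sum_{x\notin N(v)}D_x\chi-P_uD_N\chi .
\]
For $x\notin N(v)$ the weight $\omega$ does not depend on $\sigma_x$. Hence $D_x(\omega\chi)=\omega D_x\chi$, and $\ip{\omega\chi}{D_x\chi}=\E[\omega(D_x\chi)^2]\ge0$. With $h=P_u(\omega\chi)$, we conclude that
\begin{equation}\label{eq:n3}
X^2\ge H(\chi)-2\ip h{D_N\chi}.
\end{equation}

By \eqref{eq:s1} at the vertex $u$, we have $\|D_uD_Nh\|\le\epsilon\,\En_N(h)^{1/2}$. Therefore
\[
|\ip h{D_N\chi}|=|\ip{D_uD_Nh}\chi|\le\epsilon\,\En_N(h)^{1/2}X .
\]
The same bound gives
\[
\En_N(h)=\ip{D_Nh}{\omega\chi}-\ip{D_uD_Nh}{\omega\chi}\le\En_N(h)^{1/2}\bigl(\En_N(\omega\chi)^{1/2}+\epsilon\|\omega\chi\|\bigr).
\]
As $G$ is triangle-free, $N$ is disjoint from $N(v)$. So $\En_N(\omega\chi)\le w_0^2\,\En_N(\chi)\le w_0^2X^2$. Also $\|\omega\chi\|\le w_0X$. It follows that $\En_N(h)^{1/2}\le3X$ and $|\ip h{D_N\chi}|\le3\epsilon X^2$. Substituting in \eqref{eq:n3} proves \eqref{eq:n2}.
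\end{proof}

We can now prove the contraction estimate.

\begin{lem}\label{lem:contract}
If $\beta$ is a sufficiently large absolute constant, then for every function $g$ and every vertex $v$,
\[
X_v(g)\le\|D_vD_Vg\|+\rho\max_{u\in N[v]}X_u(g).
\]
\end{lem}

\begin{proof}
We have $D_vD_xP_v=0$ for $x\notin N(v)$. Writing $g=D_vg+P_vg$ therefore gives
\[
D_vD_VD_vg=D_vD_Vg-D_vD_{N(v)}P_vg .
\]
The last term vanishes if $v$ is isolated. Otherwise, let $M=\max_{u\in N[v]}X_u(g)$. For each $u\in N(v)$, Lemmas~\ref{lem:avail}, \ref{lem:hardy} and~\ref{lem:norm} with $\chi=D_ug$ give
\[
\Delta(v)\,\E\Bigl[\frac{Q_{uv}}{A_v}(D_ug)^2\Bigr]\le\Bigl(\frac{1.921}{1.924}+O(\beta^{-1/2})\Bigr)M^2 .
\]
By \eqref{eq:s2} and \eqref{eq:n1},
\[
\|D_vD_{N(v)}P_vg\|\le\Bigl(\sqrt{\frac{1.921}{1.924}}+O(\beta^{-1/2})\Bigr)M .
\]
The square root is less than $0.9993$. We fix $\beta$ so large that Lemma~\ref{lem:avail} applies and the last factor in parentheses is at most $\rho=0.9995$.
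\end{proof}

It remains to deduce Theorem~\ref{thm:cov}. Since $s_v\ge2$ for all $v$, any coloring can be turned into any other coloring $\tau$ by changing one vertex at a time \cite{Jer}: for each $v$ in turn, move the neighbors of $v$ that have the color $\tau_v$ to other available colors, and then give $v$ the color $\tau_v$. Hence the kernel of the self-adjoint operator $D_V$ consists of the constants, and there is a function $g$ with
\[
D_Vg=f-\E f .
\]

Let $M_\ell$ be the largest value of $X_v(g)$ over the vertices with $d(v,U)\ge\ell$, or zero if there are none. We have $D_vD_Vg=D_vf$, which vanishes for $v\notin U$. So Lemma~\ref{lem:contract} gives
\[
M_0\le\max_x\|D_xf\|+\rho M_0,\qquad M_\ell\le\rho M_{\ell-1}\quad(\ell\ge1).
\]
Together with \eqref{eq:n1}, this shows that
\[
\|D_vg\|\le X_v(g)\le\frac{\rho^{\,d(v,U)}}{1-\rho}\max_x\|D_xf\| .
\]
Finally, $\Cov(\psi,f)=\ip\psi{D_Vg}=\sum_v\ip{D_v\psi}{D_vg}$. Applying Cauchy--Schwarz to each term completes the proof of Theorem~\ref{thm:cov}. \qed

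\section{Conclusion}\label{sec:conc}

Lists of size $\frac65\Delta(v)+\beta$ suffice for strong spatial mixing on all triangle-free graphs of bounded degree. We made no attempt to optimize $\beta$ or $\rho$, and the value of $\beta$ given by the proof is very large.

The ratio $6/5$ comes from comparing $e^{1/\alpha}/\alpha$, the typical upper bound on $\Delta(v)/A_v$, with the constant $1.924$ of Lemma~\ref{lem:hardy}. A calculation in the Poisson limit, which we have not used, indicates that better weights would lower the ratio only to about $1.195$. If $D_ug$ did not depend on the other neighbors of $v$, the constant would be $\min_{y>0}e^y/y=e$, which corresponds to the conjectured ratio $1$. Such dependence does arise when many vertices share much of the neighborhood of $v$. Those same four-cycles should increase the number of colors available at $v$, and balancing the two effects is a natural route toward every ratio $\alpha>1$. That statement remains open, as does the conjecture that $\Delta(v)+2$ colors suffice.

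\end{document}
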